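\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont,mathrsfs}
\usepackage[left=2cm,right=2cm,top=1.8cm,bottom=1.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\HL}{\mathbf{(H)}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}\newtheorem{remark}{Remark}

\title{Optimal observation domains for wave and Schr\"odinger equations,\\ without quantum ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a bounded open set $\Omega\subset\R^d$, a time $T>0$ and $L\in(0,1)$, we maximize the observability constant over the subsets of $\Omega$ of volume fraction $L$. For the Schr\"odinger equation, and for the wave equation observed through its local energy, we prove that the optimal value is exactly $LT$ and that there is no relaxation gap. We also prove that the randomized (spectral) problem always has value $L$, which was known only under quantum ergodicity assumptions or in special geometries. For waves, no optimal set exists unless $T$ belongs to a countable set. These results hold for Lipschitz coefficients, and for $d\geq2$ this is the exact threshold: for any weaker modulus of continuity, a generic medium is observable from no set of volume fraction less than one. The main step is the construction of a set on which all eigenfunctions and quasimodes are almost equidistributed.
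\end{abstract}

\noindent\textbf{Keywords:} wave equation, Schr\"odinger equation, observability, shape optimization, relaxation gap.

\medskip

\noindent\textbf{AMS classification:} 93B07, 35L05, 35P20, 49J45, 58J51.

\section{Introduction}

Let $d\in\N^*$ and let $\Omega$ be a bounded open subset of $\R^d$, with no regularity assumed. Let $\rho$ be a function and $G$ a field of real symmetric matrices on $\Omega$ such that $\Lambda^{-1}\leq\rho\leq\Lambda$ and $\Lambda^{-1}I\leq G\leq\Lambda I$ for some $\Lambda\geq1$. We set
$$
A=-\rho^{-1}\dv(G\nabla\,\cdot\,),
$$
acting in $L^2(\Omega,\rho\,dx)$, whose norm is denoted by $\Vert\cdot\Vert$. We consider, with Dirichlet boundary conditions, the wave and Schr\"odinger equations
\begin{align}
\partial_{tt}y+Ay&=0, & e(y)&=\rho|\partial_ty|^2+G\nabla y\cdot\nabla\bar y,\label{wave}\\
i\partial_ty-Ay&=0, & e(y)&=\rho|y|^2.\label{schro}
\end{align}
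In both cases $E(y)=\int_\Omega e(y)\,dx$ is conserved. We write $|\omega|=\int_\omega dV$, where $dV=\rho^{d/2}(\det G)^{-1/2}dx$ is the volume of the metric $\rho G^{-1}$. This is the Lebesgue measure for $A=-\triangle$, and the Riemannian volume for a Laplace--Beltrami operator.

The equation is \emph{observable} on a measurable set $\omega$ in time $T$ if $C\,E(y)\leq\int_0^T\!\int_\omega e(y)\,dx\,dt$ for some $C>0$ and all solutions. For waves in a smooth setting, this is governed by the geometric control condition \cite{BLR}. The best constant, called the \emph{observability constant}, is $C_T(\one_\omega)$, where
$$
C_T(a)=\inf\left\{\int_0^T\!\!\int_\Omega a(x)\,e(y)\,dx\,dt\ \Big\vert\ y\text{ is a solution},\ E(y)=1\right\}.
$$
It measures how stably a solution can be recovered from sensors occupying $\omega$. Given $L\in(0,1)$, the search for the best sensors of prescribed volume is the problem
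\begin{equation}\label{P}
\boxed{\delta_T=\sup_{\one_\omega\in\mathcal U_L}C_T(\one_\omega)}\qquad
\mathcal U_L=\{\one_\omega\mid\omega\subset\Omega\text{ measurable},\ |\omega|=L|\Omega|\}.
\end{equation}
Replacing $\mathcal U_L$ by its weak-star closure leads to the relaxed problem
\begin{equation}\label{Pbar}\tag{$\mathscr P_T$}
\boxed{\bar\delta_T=\max_{a\in\overline{\mathcal U}_L}C_T(a)}\qquad
\overline{\mathcal U}_L=\Big\{a\in L^\infty(\Omega;[0,1])\ \Big\vert\ \int_\Omega a\,dV=L|\Omega|\Big\}.
\end{equation}
Since $C_T$ is only upper semicontinuous for the weak-star topology, there could be a \emph{gap} $\delta_T<\bar\delta_T$.

Mazari-Fouquer, Privat and Tr\'elat \cite{MPT} formulate these two problems for general linear evolution systems, before studying parabolic ones in large time. They point out that the maximization of $C_T$ is unsolved, apart from numerical work on the string such as \cite{Munch}, and that one knows neither whether a gap can occur nor whether an optimal set exists.

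Most of the existing theory concerns a \emph{randomized} observability constant. For \eqref{wave} and \eqref{schro}, it leads to the spectral criterion
$$
J(a)=\inf_{j\in\N^*}\int_\Omega a\rho|\phi_j|^2\,dx,
$$
where $(\phi_j)_{j\in\N^*}$ is a Hilbert basis of eigenfunctions of $A$, with eigenvalues $0<\lambda_1\leq\lambda_2\leq\cdots$. On an interval, the supremum of $J$ over $\mathcal U_L$ is $L$, and it is reached only for $L=1/2$ (see \cite{HH,PTZ1}). The central result of Privat, Tr\'elat and Zuazua \cite{PTZ2} is that the supremum is still $L$ in higher dimension under quantum ergodicity assumptions. These require, in particular, that the whole sequence $|\phi_j|^2$ converge weakly to the uniform density. This property is known in very few cases, and it fails in the disk (treated separately in \cite{PTZ2}) and on the sphere. To our knowledge, the general case has remained open and no example of a gap was known. For the deterministic constant, the closest results are those of Humbert, Privat and Tr\'elat. On a closed manifold, they express $\lim C_T/T$ through a spectral quantity and the time spent by geodesics in $\omega$ \cite{HPT1}. They also show that random checkerboards are almost optimal for the second quantity on the flat two-dimensional torus \cite{HPT2}.

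In this article we answer the three questions above (value, gap, existence) for \eqref{wave}, and the first two for \eqref{schro}. We also remove all ergodicity assumptions from the theorem of \cite{PTZ2}. Parabolic equations are not considered.

\smallskip

The results are stated in Section~\ref{sec:main}, together with examples and an outline of the method. They are proved in Section~\ref{sec:proofs}. Section~\ref{sec:concl} contains applications to controllability and to the optimal damping of waves, and some open problems.

\section{Optimal values and maximizers}\label{sec:main}
\subsection{Main results}

We make a single assumption.
\begin{itemize}
\item[$\HL$] The coefficients $\rho$ and $G$ are locally Lipschitz in $\Omega$.
\end{itemize}

\begin{theorem}\label{th:value}
Under $\HL$, for every $L\in(0,1)$ and every $T>0$, both equations \eqref{wave} and \eqref{schro} satisfy
$$
\delta_T=\bar\delta_T=LT,
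$$
and, for every basis of eigenfunctions,
$$
\sup_{\one_\omega\in\mathcal U_L}J(\one_\omega)=\max_{a\in\overline{\mathcal U}_L}J(a)=L.
$$
More precisely, for every $\eps>0$ there is an open set $\omega$ with $|\omega|=L|\Omega|$ such that
$$
\Big|\int_\omega\rho|\phi|^2\,dx-L\Big|\leq\eps\qquad\text{for every normalized eigenfunction }\phi,
$$
and such that $C_T(\one_\omega)\geq LT-\eps(1+T)$ for both equations and all $T>0$.
\end{theorem}

\begin{theorem}\label{th:unique}
Under $\HL$, there is an at most countable set $\mathcal T\subset(0,+\infty)$ such that, for the wave equation, for every $T\notin\mathcal T$ and every $L\in(0,1)$, the constant $a\equiv L$ is the unique solution of \eqref{Pbar}. In particular, Problem~\eqref{P} then has no solution.
\end{theorem}

Theorem~\ref{th:value} rests on the following statement, in which no boundary condition is imposed.

\begin{theorem}\label{th:equi}
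Under $\HL$, let $a:\Omega\to[0,1]$ be continuous and let $\eps>0$. There is an open set $\omega\subset\Omega$ with $|\omega|=\int_\Omega a\,dV$ such that $h=\one_\omega-a$ satisfies
\begin{equation}\label{equi}
\Big|\int_\Omega h\rho|u|^2\,dx\Big|+\frac1{1+|\lambda|}\Big|\int_\Omega h\,G\nabla u\cdot\nabla\bar u\,dx\Big|
\leq\eps\Big(\Vert u\Vert^2+\frac{\Vert Au-\lambda u\Vert^2}{1+|\lambda|}\Big)
\end{equation}
for every $\lambda\in\R$ and every $u\in H^1(\Omega)$ such that $\dv(G\nabla u)\in L^2(\Omega)$.
\end{theorem}

Our last main result shows that a gap does occur below Lipschitz regularity. Let $m$ be an increasing concave modulus of continuity. Let $X_m$ be the closure of $C^\infty(\R^d)|_{\overline\Omega}$ for the norm
$$
\Vert\rho\Vert_m=\sup|\rho|+\sup_{x\neq x'}\frac{|\rho(x)-\rho(x')|}{m(|x-x'|)},
$$
and let $X_m^+$ be the open subset of functions that are positive on $\overline\Omega$. If $m(r)/r$ is bounded, all elements of $X_m$ are Lipschitz. Otherwise $m(r)/r\to+\infty$ as $r\to0$.

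\begin{theorem}\label{th:gap}
Assume that $d\geq2$, that $G=I$ and that $m(r)/r\to+\infty$ as $r\to0$. For every $\rho$ in a dense $G_\delta$ subset of $X_m^+$, every measurable set $\omega$ with $|\omega|<|\Omega|$ satisfies
$$
J(\one_\omega)=0\qquad\text{and}\qquad C_T(\one_\omega)=0\quad\forall T>0,
$$
for both equations and every basis of eigenfunctions. Hence $\delta_T=0<LT\leq\bar\delta_T$ for all $L$ and $T$.
\end{theorem}

\begin{remark}\label{rk:velocity}
As in \cite{MPT}, we observe the whole state, which for waves is $(\partial_ty,\nabla y)$. It is also customary to observe only $\rho|\partial_ty|^2$. For the corresponding constant $C_T^{\rm vel}$, our proof gives
\begin{equation}\label{velocity}
\frac L2\Big(T-\frac1{\sqrt{\lambda_1}}\Big)\leq\sup_{\mathcal U_L}C_T^{\rm vel}\leq\max_{\overline{\mathcal U}_L}C_T^{\rm vel}\leq\frac{LT}2,
\qquad
\sup_{\one_\omega\in\mathcal U_L}\liminf_{T\to+\infty}\frac{C_T^{\rm vel}(\one_\omega)}T=\frac L2.
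\end{equation}
This settles the large-time behavior of the optimal value. We do not determine it exactly for a fixed $T$.
\end{remark}

\begin{remark}
In \cite[Section 4.3]{MPT} it is asked, for parabolic systems, whether relaxed maximizers are characteristic functions and whether they are quadratically stable in $L^1$. For \eqref{wave} and $T\notin\mathcal T$, both properties fail. Indeed the maximizer is constant, and there is a maximizing sequence that stays at $L^1$ distance $2L(1-L)|\Omega|$ from it.
\end{remark}

\subsection{Examples and comments on the assumptions}

\paragraph{The Dirichlet-Laplacian: explicit sets.}
Let $A=-\triangle$, let $\Omega$ be Lipschitz, and place the origin outside $\overline\Omega$. For $N$ large, define
\begin{equation}\label{explicit}
\omega_N=\big\{x\in\Omega\mid N\log|x|\in(0,\alpha_N)+\Z\big\}\cup\big\{x\in\Omega\mid\operatorname{dist}(x,\partial\Omega)<N^{-1/18}\big\},
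\end{equation}
where $\alpha_N$ is chosen so that $|\omega_N|=L|\Omega|$. Then $J(\one_{\omega_N})\geq L-CN^{-1/18}$ (see Remark~\ref{rk:rate}). Thus concentric shells and a thin boundary layer form a maximizing sequence, whatever the billiard dynamics.

\paragraph{Manifolds and other boundary conditions.}
Up to a null set, a relatively compact open subset of a Riemannian manifold is a finite disjoint union of chart domains. Since Theorem~\ref{th:equi} involves no boundary condition, it applies to such sets, and to Neumann or Robin eigenfunctions. For instance, one subset of the sphere carries between $L-\eps$ and $L+\eps$ of the mass of every spherical harmonic, although spherical harmonics can concentrate on any great circle. In Theorem~\ref{th:value}, the statements on $J$ and on \eqref{schro} use the boundary condition only through selfadjointness and a small-time Gaussian bound for the heat kernel. They therefore hold on closed manifolds, and for Neumann or Robin conditions on Lipschitz domains.

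\paragraph{Exceptional times.}
The set $\mathcal T$ cannot always be empty. For the string $\Omega=(0,\pi)$, d'Alembert's formula shows that $\int_0^{2\pi}e(y)\,dt$ does not depend on $x$. Every admissible set is then optimal for $T=2\pi$.

\paragraph{On the sharpness of $\HL$.}
Theorem~\ref{th:gap} covers H\"older and log-Lipschitz media. Castro and Zuazua \cite{CZ} constructed H\"older densities whose eigenfunctions concentrate at a point, which prevents observation away from that point. Finer one-dimensional results are in \cite{FZ}, and positive results for $C^1$ metrics and their Lipschitz perturbations are in \cite{BDL}. To produce a gap, one medium must defeat all measurable sets, including open dense ones.

\subsection{Comments on the strategy of proof}

Clearly $C_T(L)=LT$ and $J(L)=L$. The matching upper bounds follow, as in \cite{PTZ2}, by averaging over eigenfunctions. The difficulty is to imitate the constant $L$ by a set at all frequencies at once.

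Weak-star approximation controls only finitely many modes, and periodic microstructures do fail. On $(0,\pi)$, intervals of length $L\pi/N$ centered at the zeros of $\sin Nx$ capture the fraction $L-\sin(\pi L)/\pi$ of this mode, however large $N$ is. In higher dimension, waves can also travel along the corridors of the structure. Geometric optics detects the second obstruction but not the first, which occurs when the wavelength is comparable to the scale of the set.

We use spherical shells that are periodic in $\log|x|$. Their curvature removes corridors and their varying spacing removes resonances. Their Fourier modes $|x|^{i\xi}$ are eigenfunctions of the dilations, and this lets us treat all frequencies with one Green identity between two dilated copies of a quasimode. The identity is a finite version of the Rellich--Morawetz multiplier, or of Mourre's commutator \cite{Mourre}. It involves only first differences of the coefficients, which explains $\HL$.

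Below Lipschitz regularity, a small perturbation of $\rho$ can fill a fixed fraction of a tiny ball with spherical waveguides. Theorem~\ref{th:gap} then follows from the Lebesgue density theorem, once the guided modes are shown to be close to true eigenfunctions. For this last point we use a spectral flow argument in the spirit of Hassell \cite{Hassell}.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:equi}}

Given $\lambda\in\R$, set $k=(1+|\lambda|)^{1/2}$ and $P=-\dv(G\nabla\,\cdot\,)-\lambda\rho$. All constants below are independent of $\lambda$. For an open set $O$ and $u\in H^1(O)$, define the norm $\mathcal N_O$ by
$$
\mathcal N_O(u)^2=\inf\left\{\int_O\Big(|u|^2+\frac{|\nabla u|^2}{k^2}+\frac{|f|^2}{k^2}+|F|^2\Big)dx\ \Big\vert\ Pu=f+\dv F\text{ in }O\right\}.
$$
Its square is superadditive in $O$. Since
$P(\chi u)=\chi f-\nabla\chi\cdot(F+G\nabla u)+\dv(\chi F-uG\nabla\chi)$, we have
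\begin{equation}\label{cutoff}
\mathcal N_O(\chi u)\leq C\Vert\chi\Vert_{W^{1,\infty}}\,\mathcal N_O(u).
\end{equation}

\paragraph{Equidistribution on logarithmic shells.}
Let $R>1$, $\mathbb B=\{|x|<R\}$ and $\mathcal C=\{1/R<|x|<R\}$. In this paragraph the coefficients are defined on $\mathbb B$. We call them \emph{$\eta$-flat} if $G-I$ and $\rho-1$ are bounded by $\eta$ and $\eta$-Lipschitz. Constants depend only on $d$ and $R$.

\begin{lemma}\label{lem:osc}
Let $\xi\geq2$ and assume that the coefficients are $\eta$-flat with $\eta\leq1/\xi$. For every $u\in H^1$ with compact support in $\mathcal C$,
$$
\Big|\int|x|^{i\xi}|u|^2\,dx\Big|\leq C\xi^{-1/6}\,\mathcal N_{\mathbb B}(u)^2.
$$
\end{lemma}

\begin{proof}
Assume that $\mathcal N_{\mathbb B}(u)=1$, and take an almost optimal pair $(f,F)$. Since $\dv(|x|^{i\xi}x)=(d+i\xi)|x|^{i\xi}$, an integration by parts bounds the integral by $Ck/\xi$. We may thus assume that $k\geq\xi^{4/5}$. In particular $|\lambda|\geq k^2/2$.

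Let $u_s(x)=e^{ds/2}u(e^sx)$, and define $f_s$ and $F_s$ in the same way. These dilations form a unitary group of $L^2(\R^d)$. With $G_s=G(e^s\cdot)$ and $\rho_s=\rho(e^s\cdot)$, we have
$$
-\dv(G_s\nabla u_s)=e^{2s}\lambda\rho_su_s+e^{2s}f_s+e^s\dv F_s.
$$
Set
$$
\Phi_z(s)=\int|x|^zu_s\,\bar u_{-s}\,dx,\qquad\text{so that}\qquad
\Phi_z'(s)=\int|x|^z\,x\cdot(\bar u_{-s}\nabla u_s-u_s\nabla\bar u_{-s})\,dx.
$$
We must estimate $\Phi_{i\xi}(0)$. Let $0\leq s\leq1$, $z\in\{-2,i\xi\}$ and $W=|x|^{z+2}$. Multiply the equation of $u_s$ by $W\bar u_{-s}$ and the equation of $\bar u_{-s}$ by $Wu_s$, then integrate and subtract. All integrands are supported in $\mathcal C$, and we get
\begin{multline*}
\int W(G_s-G_{-s})\nabla u_s\cdot\nabla\bar u_{-s}+\int\nabla W\cdot(\bar u_{-s}G_s\nabla u_s-u_sG_{-s}\nabla\bar u_{-s})\\
=\lambda\int W(e^{2s}\rho_s-e^{-2s}\rho_{-s})u_s\bar u_{-s}+\operatorname O(k+|z+2|).
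\end{multline*}
Here $\nabla W=(z+2)|x|^zx$, $G_{\pm s}=I+\operatorname O(\eta)$, $G_s-G_{-s}=\operatorname O(\eta s)$ and $e^{2s}\rho_s-e^{-2s}\rho_{-s}=2\sinh2s+\operatorname O(\eta s)$. Therefore
\begin{equation}\label{key}
(z+2)\,\Phi_z'(s)=2\lambda\sinh(2s)\,\Phi_{z+2}(s)+\operatorname O\big(k+\eta k^2s+|z+2|(1+\eta k)\big).
\end{equation}
We use \eqref{key} twice on $[0,S]$, where $S=\xi^{2/5}/k\leq\xi^{-2/5}$.

For $z=i\xi$, it gives $|\Phi_{i\xi}'(s)|\leq C(k^2s/\xi+k/\xi+1)$. Hence
\begin{equation}\label{slow}
|\Phi_{i\xi}(s)-\Phi_{i\xi}(0)|\leq C\xi^{-1/5}\qquad\forall s\in[0,S].
\end{equation}

For $z=-2$, it gives $|\Phi_0(s)|\leq C\min(1,(ks)^{-1})+C\eta$. Now, by changes of variable,
$$
\int u_{2s}\bar u_{2s'}\,dx=\Phi_0(s-s'),\qquad\Phi_{i\xi}(s)=e^{i\xi s}\int|x|^{i\xi}u_{2s}\bar u\,dx.
$$
The Cauchy--Schwarz inequality then yields
$$
\Big|\frac1S\int_0^S\Phi_{i\xi}(s)\,ds\Big|^2\leq\Big\Vert\frac1S\int_0^Se^{i\xi s}u_{2s}\,ds\Big\Vert_{L^2(\R^d)}^2
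\leq\frac2S\int_0^S|\Phi_0(s)|\,ds\leq C\,\frac{1+\log(kS)}{kS}+C\eta\leq C\xi^{-1/3}.
$$
Together with \eqref{slow}, this proves the lemma.
\end{proof}

For $N\in\N^*$ and an interval $I$ of length at most $1$, set $Z_{N,I}=\{x\mid N\log|x|\in I+\Z\}$.

\begin{lemma}\label{lem:shell}
Let $I$ be any interval, of length $\alpha\in[0,1]$.
\begin{itemize}
\item[(i)] If the coefficients are $(2\pi N^2)^{-1}$-flat and $u\in H^1$ has compact support in $\mathcal C$, then
$$
\Big|\int(\one_{Z_{N,I}}-\alpha)|u|^2\,dx\Big|\leq CN^{-1/6}\,\mathcal N_{\mathbb B}(u)^2.
$$
\item[(ii)] Let $R=e^2$ and $\mathcal R=\{1<|x|<e\}$. For every $\eps'>0$ there exist $N$ and $\eta>0$, independent of $I$, such that for $\eta$-flat coefficients
$$
\Big|\int_{\mathcal R}(\one_{Z_{N,I}}-\alpha)|w|^2\,dx\Big|\leq\eps'\mathcal N_{\mathbb B}(w)^2\qquad\forall w\in H^1(\mathbb B).
$$
\end{itemize}
\end{lemma}

\begin{proof}
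(i) The Erd\H os--Tur\'an inequality \cite[Chapter 1]{Montgomery} states that a finite positive measure $\mu$ on $\R/\Z$ satisfies
$$
|\mu(I)-\alpha\hat\mu(0)|\leq C\Big(\frac{\hat\mu(0)}N+\sum_{p=1}^N\frac{|\hat\mu(p)|}p\Big).
$$
Apply it to the image of $|u|^2dx$ under $x\mapsto N\log|x|$, and use Lemma~\ref{lem:osc} with $\xi=2\pi pN$.

(ii) Let $n\geq2$ be an integer, $N=n^{25}$ and $\eta=(2\pi N^2)^{-1}$. Let $0\leq\chi\leq1$ equal $1$ on $\mathcal R$, be supported in $\{-n^{-2}\leq\log|x|\leq1+n^{-2}\}$ and satisfy $|\nabla\chi|\leq Cn^2$. By (i) and \eqref{cutoff},
$$
\Big|\int(\one_{Z_{N,I}}-\alpha)|\chi w|^2\,dx\Big|\leq Cn^4N^{-1/6}\mathcal N_{\mathbb B}(w)^2=Cn^{-1/6}\mathcal N_{\mathbb B}(w)^2.
$$
The set $\{\chi\neq\one_{\mathcal R}\}$ is contained in $Z_{n,[-1/n,1/n]}$. Apply (i), with $n$ in place of $N$, to $\chi_0w$, where $\chi_0\in C_c^\infty(\mathcal C)$ is fixed and equals $1$ for $-1/2\leq\log|x|\leq3/2$. It shows that the integral of $|w|^2$ over $\{\chi\neq\one_{\mathcal R}\}$ is at most $Cn^{-1/6}\mathcal N_{\mathbb B}(w)^2$. It remains to take $n$ large.
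\end{proof}

\begin{remark}\label{rk:rate}
Consider the sets \eqref{explicit}, with $R$ such that $\overline\Omega\subset\mathcal C$. Let $\chi\in C_c^\infty(\Omega;[0,1])$ equal $1$ outside the boundary layer, with $|\nabla\chi|\leq CN^{1/18}$. Then $\one_{\omega_N}\geq\alpha_N+\chi^2(\one_{Z_{N,(0,\alpha_N)}}-\alpha_N)$. Lemma~\ref{lem:shell}(i) with $u=\chi\phi_j$ gives $J(\one_{\omega_N})\geq\alpha_N-CN^{-1/18}$. With $u=\chi$ and $\lambda=0$, it gives $\alpha_N\geq L-CN^{-1/18}$.
\end{remark}

\paragraph{Reduction to scalar densities.}
We return to $\Omega$. Let $u$ be as in Theorem~\ref{th:equi}, set $M=\Vert u\Vert+k^{-1}\Vert Au-\lambda u\Vert$, and let $O'\Subset\Omega$ be open. The Caccioppoli inequality and interior $H^2$ regularity give
$\Vert\nabla u\Vert_{L^2(O')}\leq C_{O'}kM$ and $\Vert\nabla^2u\Vert_{L^2(O')}\leq C_{O'}k^2M$. Moreover
$$
P(\partial_ju)=\partial_j(Pu)+\dv\big((\partial_jG)\nabla u\big)+\lambda(\partial_j\rho)u.
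$$
It follows that
\begin{equation}\label{interior}
\mathcal N_{O'}(w)\leq C_{O'}M\qquad\text{for }w=u\text{ and for }w=k^{-1}(\partial_ju\pm\partial_lu).
\end{equation}
By polarization, $\rho|u|^2$ and $k^{-2}G\nabla u\cdot\nabla\bar u$ are finite sums of terms $c(x)|w|^2$, where $w$ is as in \eqref{interior} and $c$ is $\rho$ or $\pm G_{jl}/4$.

\paragraph{Filling a fixed fraction of an open set.}
We claim that there is $c_0=c_0(d,\Lambda)>0$ with the following property. For every open set $O\subset\Omega$ and every $\eps>0$, there are finitely many open ellipsoidal annuli $\mathcal R_i$ with disjoint closures in $O$, and open sets $\omega_i\subset\mathcal R_i$, such that
$$
\sum_i|\mathcal R_i|\geq c_0|O|,\qquad|\omega_i|=\int_{\mathcal R_i}a\,dV,\qquad h=\sum_i(\one_{\omega_i}-a\one_{\mathcal R_i})\text{ satisfies \eqref{equi}}.
$$

Fix a compact set $K\subset O$ with $|K|\geq|O|/2$ and an open set $O'$ with $K\subset O'\Subset O$. Let $\eps'>0$, and let $N$, $\eta$, $\mathbb B$ and $\mathcal R$ be as in Lemma~\ref{lem:shell}(ii). For small $r>0$, take a maximal $2e^2\Lambda r$-separated family $(x_i)$ in $K$, and set
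$$
H_i=\big(G(x_i)/\rho(x_i)\big)^{1/2},\qquad\Theta_i(x)=x_i+rH_ix,\qquad\mathcal R_i=\Theta_i(\mathcal R).
$$
The ellipsoids $\Theta_i(\mathbb B)$ are disjoint and contained in $O'$. The closed balls of center $x_i$ and radius $2e^2\Lambda r$ cover $K$, whence $\sum|\mathcal R_i|\geq c_0|O|$.

Under $\Theta_i$, the operator $r^2\rho(x_i)^{-1}P$ becomes an operator of the same form on $\mathbb B$, with data
$$
\tilde G=\rho(x_i)^{-1}H_i^{-1}(G\circ\Theta_i)H_i^{-1},\qquad\tilde\rho=\rho(x_i)^{-1}\rho\circ\Theta_i,\qquad\tilde\lambda=r^2\lambda.
$$
By $\HL$ these coefficients are $\operatorname O(r)$-flat, hence $\eta$-flat for small $r$. The change of variable multiplies $\nabla w$, $f$ and $F$ by factors of order $r$, $r^2$ and $r$, while $\tilde k\geq rk$. The rescaled norm therefore satisfies
\begin{equation}\label{rescale}
\det(rH_i)\,\widetilde{\mathcal N}_{\mathbb B}(w\circ\Theta_i)^2\leq C\,\mathcal N_{\Theta_i(\mathbb B)}(w)^2.
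\end{equation}

Define $\omega_i=\Theta_i(\mathcal R\cap Z_{N,(0,\alpha_i)})$, where $\alpha_i\in[0,1]$ is chosen so that $|\omega_i|=\int_{\mathcal R_i}a\,dV$. As $r\to0$, the oscillations of $a$, $c$ and $dV/dx$ on $\mathcal R_i$ are $\operatorname o(1)$, uniformly in $i$. Lemma~\ref{lem:shell}(ii) with $w=1$ and $\lambda=0$ thus shows that $|\alpha_i-a|\leq C\eps'+\operatorname o(1)$ on $\mathcal R_i$. Using the lemma again, with \eqref{rescale} and \eqref{interior}, we obtain
$$
\Big|\sum_i\int_{\mathcal R_i}(\one_{\omega_i}-a)\,c\,|w|^2\,dx\Big|\leq(C\eps'+\operatorname o(1))\sum_i\mathcal N_{\Theta_i(\mathbb B)}(w)^2\leq(C\eps'+\operatorname o(1))\,C_{O'}^2M^2.
$$
The claim follows by choosing first $\eps'$ and then $r$ small enough.

\paragraph{Conclusion.}
Start from $O_1=\Omega$. Apply the claim in $O_n$ with tolerance $2^{-n}\eps$, and remove the closed annuli from $O_n$ to obtain $O_{n+1}$. Then $|O_{n+1}|\leq(1-c_0)^n|\Omega|$, so the annuli of all generations partition $\Omega$ up to a null set. The union $\omega$ of all the sets $\omega_i$ has the required volume, and summing the estimates gives \eqref{equi}.\qed

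\subsection{Proof of Theorem~\ref{th:value}}

\paragraph{Lower bounds.} We first pass from quasimodes to solutions.

\begin{lemma}\label{lem:time}
Let $h$ satisfy $|h|\leq1$ and \eqref{equi}, with $\eps\leq1$. Let $q=\rho|y|^2$ with $y$ a solution of \eqref{schro}, or let $q=\rho|\partial_ty|^2$ or $q=G\nabla y\cdot\nabla\bar y$ with $y$ a solution of \eqref{wave}. Then, with $C$ depending only on $\lambda_1$,
$$
\Big|\int_0^T\!\!\int_\Omega hq\,dx\,dt\Big|\leq C(\eps T+\eps^{1/4})E(y)\qquad\forall T>0.
$$
\end{lemma}

\begin{proof}
By density, we may assume that $y$ involves finitely many modes. Set $\ell=\eps^{1/4}$. The estimate is trivial if $T\leq2\ell$. Otherwise, let $\chi\in C_c^\infty((0,T);[0,1])$ equal $1$ on $[\ell,T-\ell]$, with $\Vert\chi\Vert_{H^2}^2\leq T+C\ell^{-3}$. Inserting $\chi^2$ in the integral changes it by at most $2\ell E(y)$. It thus suffices to prove that
\begin{equation}\label{withchi}
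\Big|\int_\R\int_\Omega\chi^2hq\,dx\,dt\Big|\leq C\eps\Vert\chi\Vert_{H^2}^2E(y).
\end{equation}
Take the Fourier transform in time, with dual variable $\tau$. For \eqref{schro}, we have $(A+\tau)\widehat{\chi y}=-i\widehat{\chi'y}$. For \eqref{wave}, we have
$$
(A-\tau^2)\widehat{\chi y}=2\widehat{\chi'\partial_ty}+\widehat{\chi''y},\qquad
(A-\tau^2)\widehat{\chi\partial_ty}=2i\tau\,\widehat{\chi'\partial_ty}-\widehat{\chi''\partial_ty}.
$$
For $q=\rho|y|^2$, apply \eqref{equi} to $\widehat{\chi y}(\tau)$ with $\lambda=-\tau$. For $q=\rho|\partial_ty|^2$, apply it to $\widehat{\chi\partial_ty}(\tau)$ with $\lambda=\tau^2$. For the gradient, apply it to $\widehat{\chi y}(\tau)$ with $\lambda=\tau^2$, multiply by $1+\tau^2$, and recall that $\lambda_1\Vert y(t)\Vert^2\leq E(y)$. In each case, integration in $\tau$ and Plancherel's theorem give \eqref{withchi}.
\end{proof}

Apply Theorem~\ref{th:equi} with $a\equiv L$ and a small enough tolerance. Taking for $u$ an eigenfunction, and using Lemma~\ref{lem:time} with the conservation of $E$, we obtain the last statement of Theorem~\ref{th:value}. In particular $\delta_T\geq LT$ and $\sup_{\mathcal U_L}J\geq L$.

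\paragraph{Upper bounds.}
Write $\langle h\rangle=|\Omega|^{-1}\int_\Omega h\,dV$. The following local Weyl law is classical for smooth data. We recall why it holds in our setting.

\begin{lemma}\label{lem:weyl}
Under $\HL$, we have $\lambda_n\sim cn^{2/d}$ for some $c>0$ and, for every $h\in L^\infty(\Omega)$,
$$
\lim_{n\to+\infty}\frac1n\sum_{j=1}^n\int_\Omega h\rho|\phi_j|^2\,dx=\lim_{n\to+\infty}\frac1n\sum_{j=1}^n\frac1{\lambda_j}\int_\Omega h\,G\nabla\phi_j\cdot\nabla\bar\phi_j\,dx=\langle h\rangle.
$$
\end{lemma}

\begin{proof}
The heat kernel $K(t,x,x')=\sum e^{-t\lambda_j}\phi_j(x)\bar\phi_j(x')$ satisfies $0\leq K\leq Ct^{-d/2}e^{-|x-x'|^2/Ct}$ (see \cite{Aronson,Davies}). Fix $x\in\Omega$. The rescaled kernels $K_t(s,z,z')=t^{d/2}K(ts,x+\sqrt tz,x+\sqrt tz')$ obey the same bound. They are the heat kernels of operators whose coefficients tend to $G(x)$ and $\rho(x)$ as $t\to0$, in Lipschitz norm on compact sets. By interior parabolic estimates, $K_t$ and $\nabla_z\nabla_{z'}K_t$ are locally equicontinuous in $\{s>0\}$. Any limit solves the constant coefficient equation with a Dirac initial datum and has a Gaussian bound, so it is the Gaussian kernel. Hence, pointwise in $\Omega$,
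$$
t^{d/2}\sum_je^{-t\lambda_j}\rho|\phi_j|^2\to(4\pi)^{-d/2}\frac{dV}{dx},\qquad
t^{d/2+1}\sum_je^{-t\lambda_j}G\nabla\phi_j\cdot\nabla\bar\phi_j\to\frac d2(4\pi)^{-d/2}\frac{dV}{dx}.
$$
The first convergence is dominated. Karamata's Tauberian theorem, applied for $h\geq0$, gives the asymptotics of $\lambda_n$ and the first limit. In the second convergence, the integral of the left-hand side is $t^{d/2+1}\sum\lambda_je^{-t\lambda_j}$, which tends to the integral of the right-hand side. By Scheff\'e's lemma, this convergence holds in $L^1$. Karamata's theorem and a summation by parts give the second limit.
\end{proof}

Let $a\in\overline{\mathcal U}_L$. Since an infimum is at most an average, Lemma~\ref{lem:weyl} gives $J(a)\leq L$. Testing $C_T(a)$ on $e^{-i\lambda_jt}\phi_j$ or on $e^{i\sqrt{\lambda_j}t}\phi_j$, and averaging in $j$, gives $C_T(a)\leq LT$. This proves Theorem~\ref{th:value}.\qed

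\medskip

The same test gives $C_T^{\rm vel}(a)\leq LT/2$. Moreover, every solution of \eqref{wave} satisfies
$$
2\int_0^T\Vert\partial_ty\Vert^2dt=TE(y)+\Big[\operatorname{Re}\int_\Omega\rho\,\bar y\,\partial_ty\,dx\Big]_0^T\geq(T-\lambda_1^{-1/2})E(y).
$$
With Lemma~\ref{lem:time}, this proves \eqref{velocity}.

\subsection{Proof of Theorem~\ref{th:unique}}\label{sec:unique}

In our generality there is no billiard flow. We replace its spectral measures by quantum analogues, of the kind used by Zelditch \cite{Zelditch}.

Let $U(t)$ be the wave group on $\mathcal H=H^1_0\times L^2$, endowed with the norm $E^{1/2}$. For $p=\pm j$, set $\kappa_p=\pm\sqrt{\lambda_j}$ and $Y_p=2^{-1/2}(\phi_j/(i\kappa_p),\phi_j)$. These vectors form a Hilbert basis of $\mathcal H$, and $U(t)Y_p=e^{i\kappa_pt}Y_p$. For real $h\in L^\infty(\Omega)$, let $M_h$ be the bounded selfadjoint operator with quadratic form $\int_\Omega h\,e(Y)\,dx$. We define measures on $\R$ by
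$$
\sigma_h^n(\psi)=\frac1n\sum_{j=1}^n\sum_{p\in\Z^*}|(M_hY_j,Y_p)_{\mathcal H}|^2\,\psi(\kappa_j-\kappa_p).
$$
For $\psi\geq0$, the map $h\mapsto\sigma_h^n(\psi)^{1/2}$ is a seminorm. The second component of $M_hY_j$ is $h\phi_j/\sqrt2$, and $\Vert M_hY_j\Vert_{\mathcal H}^2\leq\int_\Omega h^2e(Y_j)\,dx$. Hence, by Lemma~\ref{lem:weyl},
\begin{equation}\label{mass}
\tfrac12\langle h^2\rangle\leq\liminf_{n\to+\infty}\sigma_h^n(\R)\leq\limsup_{n\to+\infty}\sigma_h^n(\R)\leq\langle h^2\rangle.
\end{equation}

\paragraph{Definition of $\mathcal T$.}
For real $\varphi\in C_c^\infty(\Omega)$, solutions of \eqref{wave} satisfy
$$
\frac d{dt}\int_\Omega\varphi\,e(y)\,dx=-2\operatorname{Re}\int_\Omega\partial_t\bar y\ G\nabla y\cdot\nabla\varphi\,dx.
$$
The right-hand side is a bounded Hermitian form on $\mathcal H$, with matrix $i(\kappa_{p'}-\kappa_p)(M_\varphi Y_{p'},Y_p)_{\mathcal H}$. The measures $\sigma_\varphi^n$ therefore have bounded second moments. Let $\mathcal D\subset C_c^\infty(\Omega;\R)$ be countable and dense in $L^2$. Along a common subsequence, $\sigma_\varphi^n$ converges narrowly to a measure $\sigma_\varphi$ for each $\varphi\in\mathcal D$, and $\sigma_\varphi(\R)\geq\frac12\langle\varphi^2\rangle$ by \eqref{mass}. Let $\mathcal T$ be the set of $T>0$ such that some $\sigma_\varphi$ has an atom in $\frac{2\pi}T\Z^*$. This set is at most countable and does not depend on $L$.

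\paragraph{Uniqueness.}
Let $T\notin\mathcal T$, let $a$ solve \eqref{Pbar}, and set $h=a-L$. Since $C_T(a)=LT$, the operator
$$
\Gamma=\frac1T\int_0^TU(-t)M_hU(t)\,dt
$$
satisfies $0\leq\Gamma\leq1$. With $\psi(\xi)=|\frac1T\int_0^Te^{it\xi}dt|^2$, Lemma~\ref{lem:weyl} gives
$$
\sigma_h^n(\psi)=\frac1n\sum_{j=1}^n\Vert\Gamma Y_j\Vert_{\mathcal H}^2\leq\frac1n\sum_{j=1}^n(\Gamma Y_j,Y_j)_{\mathcal H}=\frac1n\sum_{j=1}^n(M_hY_j,Y_j)_{\mathcal H}\longrightarrow\langle h\rangle=0.
$$
Hence $\sigma_h^n(\psi_\theta)\to0$ for every $\theta>0$, where $\psi_\theta=\min(1,\psi/\theta)$. The triangle inequality and \eqref{mass} yield $\sigma_\varphi(\psi_\theta)\leq\langle(\varphi-h)^2\rangle$. As $\theta\to0$, the function $\psi_\theta$ increases to $1$ outside $\frac{2\pi}T\Z^*$, which is $\sigma_\varphi$-negligible. Therefore
$$
\tfrac12\langle\varphi^2\rangle\leq\langle(\varphi-h)^2\rangle\qquad\forall\varphi\in\mathcal D.
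$$
Letting $\varphi\to h$ in $L^2$, we conclude that $h=0$. Since $\delta_T=\bar\delta_T$, a solution of \eqref{P} would also solve \eqref{Pbar}, so there is none.\qed

\subsection{Proof of Theorem~\ref{th:gap}}

Here $A=-\rho^{-1}\triangle$. We call \emph{window} a bounded open interval $I$ that contains eigenvalues and whose endpoints are not eigenvalues. We associate with it the function
$$
\Psi_I=\frac1{\#\{j\mid\lambda_j\in I\}}\sum_{\lambda_j\in I}\Big(\rho|\phi_j|^2+\frac{|\nabla\phi_j|^2}{\lambda_j}\Big),
$$
which does not depend on the choice of the basis. The compact selfadjoint operator $(-\triangle)^{-1}\rho$ on $H^1_0(\Omega)$ depends continuously on $\rho\in C^0(\overline\Omega)$. Hence $I$ remains a window for nearby densities, and $\Psi_I\in L^1(\Omega)$ depends continuously on $\rho$.

\paragraph{A spherical waveguide.}
We use coordinates $x=x_0+e^t\theta$, with $\theta\in\mathbb S^{d-1}$.

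\begin{lemma}\label{lem:guide}
Let $\rho$ be smooth and positive. Assume that $\rho=e^{-2t}q(t)$ on a shell $\{t\in\mathcal J\}\Subset\Omega$, where $\mathcal J$ is an open interval, and that the set of maximum points of $q$ in $\mathcal J$ is a compact interval $\mathcal P$ of positive length. Let $v_*$ be the first normalized Dirichlet eigenfunction of $-d^2/dt^2$ on $\mathcal P$, extended by zero. Then, after a smooth perturbation of $\rho$ supported in $\{t\in\mathcal P\}$ and arbitrarily small in $C^1$, there is a window $I$ such that $\Psi_I\,dx$ is arbitrarily close in total variation to $2v_*^2\,dt\,d\theta/|\mathbb S^{d-1}|$.
\end{lemma}

\begin{proof}
Multiplying $\rho$ by a constant only rescales the windows, so we assume that $\max q=1$. On the shell, write $u=e^{-(d-2)t/2}v$, so that $\rho|u|^2dx=q|v|^2dt\,d\theta$. Choose a real function $\varphi$, smooth and compactly supported in the interior of $\mathcal P$, with $\int\varphi'v_*^2\,dt=1$. Let $\ell$ be a large integer and $\nu=\ell+\frac{d-2}2$. We replace $q$ by $q_s=q+s\varphi'$, where $0\leq s\leq\nu^{-3}$, and call $A_s$ the resulting operator. If $A_su=\lambda u$, the component of $v$ along a spherical harmonic of degree $\ell'$ solves
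\begin{equation}\label{radial}
-v''+\nu'^2v=\lambda q_sv,\qquad\nu'=\ell'+\tfrac{d-2}2.
\end{equation}
All asymptotics below are as $\ell\to+\infty$, uniformly in $s$.

\smallskip\noindent\emph{Step 1: guided modes.}
Fix an open interval $\mathcal J_0$ with $\mathcal P\subset\mathcal J_0\Subset\mathcal J$. Let $\mu(s)$ be the first Dirichlet eigenvalue of \eqref{radial} on $\mathcal J_0$ for $\ell'=\ell$. Let $v_s$ be the positive eigenfunction with $\int q_sv_s^2=1$. Testing with $v_*$ gives $\mu(s)\leq\nu^2+\gamma$, where $\gamma=\int v_*'^2$. Any real normalized eigenfunction $v$ with eigenvalue at most $\nu^2+\gamma+\operatorname o(1)$ satisfies
$$
\int v'^2\,dt+\nu^2\int(1-q)v^2\,dt\leq\gamma+\operatorname o(1).
$$
Such functions are bounded in $H^1$, and their limits vanish outside $\mathcal P$. Up to sign, they thus converge uniformly to $v_*$. Consequently $v_s\to v_*$ and $\mu(s)=\nu^2+\gamma+\operatorname o(1)$. By orthogonality, the second eigenvalue is at least $\mu(s)+c$ for some $c>0$. Moreover
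\begin{equation}\label{speed}
\mu'(s)=-\mu(s)\int\varphi'v_s^2\,dt=-(1+\operatorname o(1))\nu^2.
\end{equation}
Let $\mathcal V$ be the space of functions $e^{-(d-2)t/2}v_s(t)Y(\theta)$, extended by zero, where $Y$ is a spherical harmonic of degree $\ell$.

\smallskip\noindent\emph{Step 2: avoiding resonances.}
Let $\Pi$ be the projection, on the shell, onto harmonics of degree $\ell$. Let $A_s^\sharp$ be defined by the same quadratic form as $A_s$, restricted to $\{u\in H^1_0(\Omega)\mid\Pi u=0\text{ for }t\in\partial\mathcal J_0\}$. It is the orthogonal sum of two operators. The first is the radial operator of Step 1, acting on functions of degree $\ell$ supported in $\{t\in\overline{\mathcal J_0}\}$. The second acts on functions such that $\Pi u=0$ for all $t\in\mathcal J_0$. Neither space depends on $s$.

Let $\lambda^\sharp_j(s)$ be the ordered eigenvalues of the second operator. They are continuous and piecewise analytic, with derivative $-\lambda_j^\sharp\iint\varphi'|v|^2dt\,d\theta$ for some normalized eigenfunction. Suppose that $|\lambda_j^\sharp-\mu|\leq1$. On $\mathcal P$, each component of this eigenfunction has a degree $\ell'\neq\ell$ and solves $v''+Vv=0$, where
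$$
V=\varkappa+s\lambda_j^\sharp\varphi',\qquad\varkappa=\lambda_j^\sharp-\nu'^2,\qquad|\varkappa|\geq\nu,\qquad s\lambda_j^\sharp=\operatorname O(1/\nu).
$$
Integrating the identity $(|v|^2)'''+4V(|v|^2)'+2V'|v|^2=0$ against $\varphi$ gives $|\varkappa\int\varphi'|v|^2|\leq C\int_{\mathcal P}|v|^2$. Summing over the components, we get $|d\lambda_j^\sharp/ds|\leq C\nu$. By \eqref{speed},
$$
\frac d{ds}(\lambda_j^\sharp-\mu)\geq\frac{\nu^2}2\qquad\text{whenever }|\lambda_j^\sharp-\mu|\leq1.
$$
Set $\delta=\nu^{-d-2}$. For each $j$, the set of $s$ such that $|\lambda_j^\sharp(s)-\mu(s)|\leq\delta$ is thus an interval of length at most $4\delta\nu^{-2}$. By the min-max principle, it is nonempty for $\operatorname O(\nu^d)$ indices only. These intervals have total length $\operatorname O(\nu^{-4})$, so they do not cover $[0,\nu^{-3}]$. We fix $s$ outside them. Then $\mu$ is the only eigenvalue of $A_s^\sharp$ in $[\mu-\delta,\mu+\delta]$, and its eigenspace is $\mathcal V$.

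\smallskip\noindent\emph{Step 3: true eigenfunctions.}
Let $\ell'=\ell$ and $|\lambda-\mu|\leq1$. Near $\partial\mathcal J_0$ we have $\nu^2-\lambda q_s\geq c\nu^2$, so solutions of \eqref{radial} satisfy $(|v|^2)''\geq2c\nu^2|v|^2$ there. By the maximum principle, those that are bounded in $L^2$ are $\operatorname O(e^{-c\nu})$, with their derivatives, on a fixed neighborhood of $\partial\mathcal J_0$. The same holds for $v_s$ on the part of this neighborhood that lies in $\mathcal J_0$. Here and below, $c>0$ may decrease from line to line. Let $\zeta(t)$ be a cutoff supported in this neighborhood and equal to $1$ near $\partial\mathcal J_0$.

Let $u$ be either a normalized eigenfunction of $A_s$ with eigenvalue $\lambda\in[\mu-\delta/2,\mu+\delta/2]$, or a unit vector of $\mathcal V$, with $\lambda=\mu$. Then $\tilde u=u-\zeta\Pi u$ lies in the domains of $A_s$ and $A_s^\sharp$, the two operators agree on it, and
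$$
\Vert\tilde u-u\Vert_{H^1}+\Vert(A_s-\lambda)\tilde u\Vert=\operatorname O(e^{-c\nu}).
$$
In the first case, the spectral theorem for $A_s^\sharp$ shows that $\lambda=\mu+\operatorname O(e^{-c\nu})$ and that $u$ is $\operatorname O(e^{-c\nu})$-close to $\mathcal V$ in $H^1$. In the second case, the spectral theorem for $A_s$ shows that $u$ is $\operatorname O(e^{-c\nu})$-close to the spectral subspace of $A_s$ associated with $I=(\mu-\delta/2,\mu+\delta/2)$. Thus $I$ is a window. This subspace and $\mathcal V$ have dimension $\operatorname O(\nu^d)$. They therefore have the same dimension, and orthonormal bases that are exponentially close in $H^1$.

Up to $\operatorname o(1)$ in $L^1$, the function $\Psi_I$ is then the average of $\rho|u|^2+\mu^{-1}|\nabla u|^2$ over an orthonormal basis of $\mathcal V$. By rotation invariance, this average corresponds to the measure
$$
\Big(q_sv_s^2+\frac{\ell(\ell+d-2)v_s^2+(v_s'-\frac{d-2}2v_s)^2}{\mu}\Big)\frac{dt\,d\theta}{|\mathbb S^{d-1}|}.
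$$
By Step 1, it converges to the announced limit.
\end{proof}

\paragraph{The Baire argument.}
Let $C_0=20e^d/|\mathbb S^{d-1}|$ and $K_n=\{x\in\Omega\mid\operatorname{dist}(x,\partial\Omega)\geq1/n\}$. Let $\mathcal O_n$ be the set of $\rho\in X_m^+$ for which there exist $r\in(0,1/2n)$ and finitely many points $x_i\in K_n$ such that:
\begin{itemize}
\item every point of $K_n$ is within distance $4r$ of some $x_i$;
\item for each $i$, some finite convex combination $\Psi^i$ of functions $\Psi_I$ satisfies
\begin{equation}\label{dominated}
\int_\Omega\big(\Psi^i-C_0r^{-d}\one_{B(x_i,r)}\big)_+\,dx<\frac1n.
\end{equation}
\end{itemize}
The set $\mathcal O_n$ is open, by continuity of $\rho\mapsto\Psi_I$. To prove that it is dense, we use the following consequence of $m(r)/r\to+\infty$: a sequence that tends uniformly to $0$, with bounded Lipschitz constants, tends to $0$ in $X_m$.

Let $\rho$ be smooth and positive, and let $(x_i)$ be a maximal $4r$-separated family in $K_n$. Modify $\rho$ in the disjoint balls $B(x_i,2r)$ so that it becomes constant on each $B(x_i,r)$. The modification has size $\operatorname O(r)$ and Lipschitz constant $\operatorname O(1)$. It is thus small in $X_m$ for small $r$, which we now fix.

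Let $p$ be a smooth $1$-periodic function, vanishing near the integers, such that $2t+p(t)$ equals $1$ on $[2/5,3/5]$ and is less than $1$ on the rest of $[1/5,4/5]$. For $N\in\N^*$, multiply $\rho$ by
$$
\exp\Big(\frac1N\,p\Big(N\log\frac{|x-x_i|}r\Big)\Big)\qquad\text{on each annulus }\{r/e<|x-x_i|<r\}.
$$
This modification has size $\operatorname O(1/N)$ and Lipschitz constant $\operatorname O(1/r)$. It is small in $X_m$ for large $N$, which we now fix. Each annulus then contains $N$ disjoint shells as in Lemma~\ref{lem:guide}. Their intervals $\mathcal P$ have length $1/(5N)$, so that $v_*^2\leq10N$.

Apply the lemma to these finitely many shells one after the other, each perturbation being small enough to preserve the windows and the approximations already obtained. Let $\Psi^i$ be the average of the $N$ functions $\Psi_I$ attached to the $i$-th annulus. The measure $\Psi^idx$ is as close as we wish to a measure carried by the annulus and bounded by $20\,dt\,d\theta/|\mathbb S^{d-1}|\leq C_0r^{-d}dx$. This gives \eqref{dominated}, and $\mathcal O_n$ is dense.

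\paragraph{Conclusion.}
By Baire's theorem, $\bigcap_n\mathcal O_n$ is dense in $X_m^+$. Let $\rho$ belong to it, let $|\omega|<|\Omega|$, and let $x$ be a density point of $\Omega\setminus\omega$. For large $n$, take $r$ and $x_i$ as in the definition of $\mathcal O_n$, with $|x-x_i|\leq4r$. Then
$$
\inf_j\int_\omega\Big(\rho|\phi_j|^2+\frac{|\nabla\phi_j|^2}{\lambda_j}\Big)dx\leq\int_\omega\Psi^i\,dx\leq\frac1n+\frac{C_0}{r^d}\int_{B(x,5r)}\one_\omega\,dx,
$$
and the right-hand side tends to $0$ as $n\to+\infty$. Hence $J(\one_\omega)=0$. Testing on single modes gives $C_T(\one_\omega)=0$ for both equations. Finally, $\bar\delta_T\geq C_T(L)=LT$.\qed

\section{Conclusion and further comments}\label{sec:concl}

For the wave and Schr\"odinger equations, the best observability constant does not depend on the geometry of the domain or on the concentration of its eigenfunctions. What matters is the regularity of the medium. We end with two applications and some open problems.

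\subsection{Controllability}

By the Hilbert Uniqueness Method (see \cite{TW}), the cost of steering unit data to zero in time $T$ for $i\partial_ty-Ay=\one_\omega u$, with $L^2$ controls, is $C_T(\one_\omega)^{-1/2}$. Under $\HL$, the infimum of this cost over actuators of volume $L|\Omega|$ is therefore exactly $(LT)^{-1/2}$, for every $T>0$. For $\partial_{tt}y+Ay=\one_\omega u$ in the energy space, the cost is $C_T^{\rm vel}(\one_\omega)^{-1/2}$. By \eqref{velocity}, its infimum is $(LT/2)^{-1/2}(1+\operatorname O(1/T))$ as $T\to+\infty$.

\subsection{Optimal damping}

For $b\in L^\infty(\Omega;\R_+)$, let $S_b(t)$ be the contraction semigroup on $\mathcal H$ associated with $\partial_{tt}y+Ay+2b\,\partial_ty=0$. Its decay rate is
$$
\gamma(b)=\lim_{t\to+\infty}\frac{-\log\Vert S_b(t)\Vert}t=\sup_{t>0}\frac{-\log\Vert S_b(t)\Vert}t.
$$
The criterion $J$ appeared in \cite{HH} as the first-order approximation, for small $\beta>0$, of the problem of maximizing $\gamma(\beta\one_\omega)$ on a string. Our method gives the value of this problem without linearization and in any dimension. For smooth data, the upper bound below follows from \cite{Lebeau}; see also \cite{Sjostrand}.

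\begin{theorem}\label{th:damping}
Under $\HL$, if $0<\beta L\leq\sqrt{\lambda_1}$, then
$$
\sup_{\one_\omega\in\mathcal U_L}\gamma(\beta\one_\omega)=\max_{a\in\overline{\mathcal U}_L}\gamma(\beta a)=\beta L.
$$
\end{theorem}

\begin{proof}
We keep the notation of Section~\ref{sec:unique}. Let $\mathcal A$ be the generator of $U(t)$ and let $B_b(y^0,y^1)=(0,by^1)$, so that $S_b$ is generated by $\mathcal A-2B_b$.

We first prove that $\gamma(b)\leq\langle b\rangle$. Let $\pi_n$ be the orthogonal projection onto the span of $\phi_1,\dots,\phi_n$, and let $\Pi_n=\pi_n\oplus\pi_n$ on $\mathcal H$. In Hilbert--Schmidt norm,
$$
\Vert(1-\Pi_n)B_b\Pi_n\Vert_{\rm HS}^2=\sum_{j=1}^n\Vert(1-\pi_n)(b\phi_j)\Vert^2=\operatorname o(n).
$$
Indeed, if $b\in C_c^\infty(\Omega)$, then $\Vert(A-\lambda_j)(b\phi_j)\Vert\leq C\sqrt{\lambda_j}$. The $j$-th term is thus at most $C\min(1,\lambda_n/(\lambda_n-\lambda_j)^2)$, and the asymptotics of $\lambda_n$ give the claim. The general case follows by approximating $b$ in $L^2$ and applying Lemma~\ref{lem:weyl} to the square of the error.

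Let $S^n(t)$ be the semigroup generated by $\Pi_n(\mathcal A-2B_b)\Pi_n$ on the range of $\Pi_n$, which has dimension $2n$. For fixed $t$, Duhamel's formula gives $\Vert(S_b(t)-S^n(t))\Pi_n\Vert_{\rm HS}=\operatorname o(\sqrt n)$. By the arithmetic-geometric mean inequality and Lemma~\ref{lem:weyl},
$$
\frac{\Vert S^n(t)\Vert_{\rm HS}^2}{2n}\geq|\det S^n(t)|^{1/n}=\exp\Big(-\frac{2t}n\sum_{j=1}^n\int_\Omega b\rho|\phi_j|^2\,dx\Big)\longrightarrow e^{-2t\langle b\rangle}.
$$
Hence $\Vert S_b(t)\Vert\geq e^{-t\langle b\rangle}$, and $\gamma(\beta a)\leq\beta L$ on $\overline{\mathcal U}_L$.

For the constant damping $b_0=\beta L$, the function $z=e^{b_0t}y$ solves $\partial_{tt}z+(A-b_0^2)z=0$. It grows at most linearly because $A\geq b_0^2$. Thus $\gamma(b_0)=b_0$.

Finally, fix $T>0$, take $\omega$ from Theorem~\ref{th:equi} with $a\equiv L$, and set $b_1=\beta\one_\omega$. For $i=0,1$, the operators $V_i(t)=U(-t)S_{b_i}(t)$ solve $V_i'=-2D_iV_i$, where $D_i(t)=U(-t)B_{b_i}U(t)$. By Lemma~\ref{lem:time}, the selfadjoint operator $\Gamma(t)=\int_0^t(D_1-D_0)$ tends to $0$ in norm as $\eps\to0$, uniformly on $[0,T]$. An integration by parts gives
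$$
V_1(t)-V_0(t)=-2\Gamma(t)V_1(t)-4\int_0^t\Gamma D_1V_1-2\int_0^tD_0(V_1-V_0).
$$
By Gronwall's lemma, $\Vert S_{b_1}(T)-S_{b_0}(T)\Vert\to0$. Therefore $\sup_{\mathcal U_L}\gamma(\beta\one_\omega)\geq-T^{-1}\log\Vert S_{b_0}(T)\Vert$, and we conclude by letting $T\to+\infty$.
\end{proof}

\subsection{Other open questions}

\begin{itemize}
\item[(i)] For $J$ and for the Schr\"odinger equation, we do not decide when the supremum is reached by a set. Generic nonexistence is expected in \cite{PTZ2}.
\item[(ii)] Is there a gap for $C_T^{\rm vel}$ at a fixed time? By Theorem~\ref{th:equi} and Lemma~\ref{lem:time}, there is none as soon as the relaxed supremum is approached by continuous densities.
\item[(iii)] How close to $L$ can $J(\one_\omega)$ be under a bound on the perimeter of $\omega$? The sets \eqref{explicit} give a polynomial rate, whose exponent we have not tried to optimize.
\end{itemize}

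\end{document}
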